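\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cl}{\overline}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\mathrm{Id}}
\title{\bfseries Uniqueness of ground states for the nonlinear Schr\"odinger equation on convex planar domains}
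\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let \(\Om\subset\R^2\) be any bounded convex domain, and let \(p>1\) and \(\lambda>0\). We prove that the Dirichlet problem for \(-\Delta u+\lambda u=u^p\) has exactly one positive solution of least energy. If \(\partial\Om\) is smooth and positively curved, this solution is nondegenerate and is the only positive solution with a single critical point. If moreover \(\Om\) has an axis of symmetry, it is the only positive solution. The proof integrates the stress tensor behind the Pohozaev identity, passes to hodograph variables, and applies a sliding argument to the resulting equation. A shape optimization problem connects this comparison with ground states. We also show that on smooth, positively curved convex domains the Trudinger--Moser extremal is unique for all but countably many subcritical energies.
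\end{abstract}

\section{Introduction}

Let \(\Om\subset\R^2\) be a bounded domain, \(p>1\), and \(\lambda\ge0\). Every power is subcritical in the plane, so the quotient
\[
 \|v\|_{L^{p+1}}^{-2}\int_\Om\bigl(|\nabla v|^2+\lambda v^2\bigr)\dd x
\]
has a positive minimizer in \(H^1_0(\Om)\). A multiple of any such minimizer solves the stationary nonlinear Schr\"odinger equation
\begin{equation}\label{eq:pde}
 -\Delta u+\lambda u=u^p\quad\hbox{in }\Om,\qquad
 u>0\quad\hbox{in }\Om,\qquad u=0\quad\hbox{on }\partial\Om,
\end{equation}
and is called a \emph{ground state}. At the end of this scale of embeddings lies the Trudinger--Moser inequality~\cite{Moser}, according to which
\begin{equation}\label{eq:TM}
 \mathcal S(\beta):=\sup\left\{\int_\Om(e^{v^2}-1)\dd x:\ v\in H^1_0(\Om),\ \int_\Om|\nabla v|^2\dd x=\beta\right\}
\end{equation}
is finite exactly for \(\beta\le4\pi\).

In both problems the set of positive critical points reflects the shape of the domain. Malchiodi--Martinazzi--Thizy~\cite{MMT} found positive Trudinger--Moser critical points of every energy when \(\Om\) has a hole. Starting from a Pohozaev identity, Hu--Wu--Zou~\cite{HWZ} showed that their energy is bounded when \(\Om\) is simply connected. Once solutions are bounded, one wants to count them. Simple connectedness does not give uniqueness, as Dancer's dumbbell domains~\cite{Dancer88} show. The natural hypothesis, going back to Gidas--Ni--Nirenberg~\cite{GNN} and Dancer~\cite{Dancer88}, is convexity.

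For \(\lambda=0\), the Lane--Emden equation, the planar theory is now complete. Lin~\cite{Lin} proved uniqueness of the ground state on smooth strictly convex domains, and Brasco--Franzina~\cite{BF} treated all bounded convex domains. Uniqueness among all positive solutions was obtained for domains with two orthogonal axes of symmetry in~\cite{Dancer88,DGP}, and for large \(p\) by De Marchis--Grossi--Ianni--Pacella~\cite{DGIP}, who used the a priori bound of Kamburov--Sirakov~\cite{KS}. Very recently, Chen--Luo--Peng--Zhong--Zhou~\cite{CLPZZ} proved it for every \(p>1\) on smooth convex domains, and Bartolucci--Cosentino--Dutta--Thizy~\cite{BCDT} on all bounded convex domains.

Much less is known for \(\lambda>0\). Kwong~\cite{Kwong} proved uniqueness on the disk, and there are results in perturbative regimes, such as large \(\lambda\) on doubly symmetric domains~\cite{Dancer95}. The main obstacle is the loss of scale invariance. The function \(x\cdot\nabla u+\frac2{p-1}u\), on which Lin's argument rests, no longer solves the linearized equation. In addition, the nonlinearity \(u^p-\lambda u\) changes sign. To our knowledge, it has remained open whether the ground state of a convex planar domain is unique when \(\lambda>0\).

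We answer this question with no restriction on \(p\), \(\lambda>0\), or the convex domain. Let \(E(\Om)\) denote the action \(\frac{p-1}{2(p+1)}\int_\Om u^{p+1}\dd x\) of a ground state.

\begin{theorem}\label{thm:main}
Let \(p>1\) and \(\lambda>0\). On every bounded convex domain \(\Om\subset\R^2\), problem \eqref{eq:pde} has exactly one ground state. Moreover, any two such domains satisfy
\begin{equation}\label{eq:BM}
 E\bigl((1-t)\Om_0+t\Om_1\bigr)\le(1-t)E(\Om_0)+tE(\Om_1)\qquad(0\le t\le1).
\end{equation}
\end{theorem}

We call a bounded convex domain \emph{regular} if its boundary is of class \(C^{2,1/2}\) and has positive curvature. On such domains the method also applies to solutions that are not assumed to minimize anything.

\begin{theorem}\label{thm:all}
Let \(p>1\), \(\lambda>0\), and let \(\Om\subset\R^2\) be a regular convex domain.
\begin{enumerate}[label=\textup{(\alph*)}]
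\item A solution of \eqref{eq:pde} is the ground state if and only if it has exactly one critical point.
\item The ground state \(u\) is nondegenerate: \(-\Delta+\lambda-pu^{p-1}\) has trivial kernel in \(H^1_0(\Om)\).
\item If \(\Om\) is symmetric about some line, then \eqref{eq:pde} has exactly one solution.
\end{enumerate}
\end{theorem}

On a domain without an axis of symmetry, we do not exclude solutions of higher energy with several critical points. Our comparison argument also does not extend to \(\lambda<0\) or to the exponential nonlinearity; see Remark~\ref{rem:limits}. For the latter we obtain only the following weaker statement, by a short argument in the spirit of~\cite{Lin}. The extremal of the disk at \(\beta=4\pi\) is studied by Li--Sun~\cite{LiSun}.

\begin{theorem}\label{thm:TM}
Let \(\Om\subset\R^2\) be a regular convex domain. For every \(\beta\in(0,4\pi)\) outside an at most countable set, \eqref{eq:TM} has exactly one nonnegative maximizer.
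\end{theorem}

Several ingredients come from earlier work. Comparing a solution with a ground state that has the same boundary flux measure is the strategy of~\cite{BCDT} for \(\lambda=0\). Prescribing such a measure by minimizing over convex bodies follows Jerison's treatment~\cite{Jerison} of Minkowski problems. The use of directional derivatives to count critical points is as in Cabr\'e--Chanillo~\cite{CC}, and the count of boundary sign changes is as in~\cite{Lin}. Stress potentials and hodograph transformations are classical devices of planar mechanics, associated with Airy and Chaplygin. The steps that replace scale invariance here are Lemma~\ref{lem:action} and Propositions~\ref{prop:compare} and~\ref{prop:onepeak}.

The argument runs as follows. The stress tensor of a solution is divergence free, so in the plane it has a potential \(Y\). This potential maps \(\partial\Om\) onto the boundary of a convex body \(K\), which we call the flux body. In Section~\ref{sec:hodograph} we take as independent variables the direction of \(\nabla u\) and the function \(P=\frac12|\nabla u|^2+F(u)\), where \(F\) is the primitive of the nonlinearity. For a solution with one critical point, \eqref{eq:pde} becomes a degenerate elliptic equation on a cylinder, with Dirichlet datum \(K\). Although \(u\) is unstable, this new equation can be treated by the maximum principle. Section~\ref{sec:compare} shows in this way that a solution with one critical point is determined by its flux body.

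In Section~\ref{sec:shape} we minimize the sum of \(E(\Om)\) and the anisotropic perimeter defined by \(K\). A ground state of the optimal domain has flux body \(K\), and comparison with its own translates shows that it has one critical point. Together with Section~\ref{sec:compare}, this proves that any solution with one critical point is the unique ground state of its domain. Section~\ref{sec:axis} shows that on a domain with an axis of symmetry every solution has one critical point. The theorems are proved in Section~\ref{sec:proofs}, where a continuity argument shows that every convex domain is optimal for some \(K\).

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation, regularity, and convex bodies}
Fix \(p>1\) and \(\lambda>0\), and put
\[
 f(s)=s^p-\lambda s,\qquad F(s)=\frac{s^{p+1}}{p+1}-\frac{\lambda s^2}2 .
\]
The function \(F\) is negative on an interval \((0,s_0)\), and both \(F\) and \(f\) are positive on \((s_0,\infty)\). A \emph{solution} always means a solution of \eqref{eq:pde} in \(H^1_0(\Om)\), with \(\Om\) bounded and convex. Functions in \(H^1_0(\Om)\) are extended by zero.

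Solutions are bounded, and real analytic in \(\Om\). A quadratic barrier on a supporting strip gives \(u\le C\dist(\cdot,\partial\Om)\), so \(u\) is Lipschitz. Also \(u\in H^2(\Om)\), by \cite[Theorem~3.2.1.2]{Grisvard}. If \(\Om\) is regular, then \(u\in C^{2,1/2}(\cl\Om)\) and \(\nabla u\ne0\) on \(\partial\Om\), by Schauder theory and Hopf's lemma~\cite{GT}.

For \(v\ne0\), let \(A(v)=\int(|\nabla v|^2+\lambda v^2)\), \(B(v)=\int|v|^{p+1}\), and
\[
 I=\frac A2-\frac B{p+1},\qquad N=A-B,\qquad
 \Lambda(v)=\max_{s>0}I(sv)=\frac{p-1}{2(p+1)}\left(\frac{A^{p+1}}{B^2}\right)^{1/(p-1)}.
\]
As a function of \((A,B)\), the difference \(\Lambda-I\) is smooth, nonnegative, and zero for \(A=B\). Hence
\begin{equation}\label{eq:LambdaI}
 0\le\Lambda(v)-I(v)\le CN(v)^2
\end{equation}
as long as \(A(v)\) and \(B(v)\) stay in a compact subset of \((0,\infty)\). We have \(E(\Om)=\min\{\Lambda(v):0\ne v\in H^1_0(\Om)\}\). Solutions satisfy \(N(u)=0\), and the ground states are the solutions with \(I(u)=E(\Om)\). The function \(E\) is nonincreasing under inclusion and continuous under dilations, so it is continuous on convex domains in the Hausdorff distance. By the Sobolev inequality, \(E(\Om)\to\infty\) as \(|\Om|\to0\).

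The second variation at \(u\) is
\[
 Q(\varphi,\psi)=\int_\Om\bigl(\nabla\varphi\cdot\nabla\psi-f'(u)\varphi\psi\bigr)\dd x,\qquad Q(\psi)=Q(\psi,\psi).
\]
It satisfies \(Q(u,\psi)=-(p-1)\int u^p\psi\) for \(\psi\in H^1_0(\Om)\). If \(u\) is a ground state, then \(Q\ge0\) on the hyperplane \(\int u^p\psi=0\), so \(u\) has Morse index one.

We write \(n(\vt)=(\cos\vt,\sin\vt)\), \(\tau(\vt)=(-\sin\vt,\cos\vt)\), and \(R(a_1,a_2)=(a_2,-a_1)\), so that \(R\tau=n\). On \(\partial\Om\), the vectors \(n\) and \(\tau\) are the outer normal and the positive tangent, and \(\kappa\) is the curvature. A support function is regarded either as a function of \(\vt\) or as a positively homogeneous function on \(\R^2\). A convex domain is regular exactly when its support function \(h\) lies in \(C^{2,1/2}(S^1)\) and \(h+h''>0\). The boundary point with normal \(n\) is then \(hn+h'\tau\), and \(h+h''=1/\kappa\).

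We use the following facts from~\cite{Schneider}. Any \(h\in C^2(S^1)\) with \(h+h''>0\) is the support function of a convex body, whose Steiner point \(\frac1\pi\int_0^{2\pi}hn\dd\vt\) lies in its interior. For a compact convex set \(K\) with support function \(k\), the anisotropic perimeter
\[
 L_K(\Om)=\int_{\partial\Om}k(n)\dd\sigma
\]
is twice the mixed area of \(K\) and \(\Om\). It is therefore symmetric in the two sets, and it is translation invariant, monotone, continuous, and Minkowski linear in each. Finally, \(k\) is sublinear, so replacing arcs by chords shows that every positively oriented Lipschitz Jordan curve \(\Gamma\) satisfies
\begin{equation}\label{eq:hull}
 L_K(\conv\Gamma)\le\int k\bigl(R\,\Gamma'(s)\bigr)\dd s .
\end{equation}

\subsection{Auxiliary results}

\begin{theorem}[Moving planes \cite{GNN,BN}]\label{thm:GNN}
If \(\Om\) is bounded, convex, and symmetric about \(\{x_2=0\}\), then every solution is even in \(x_2\), and \(\partial_2u<0\) in \(\Om\cap\{x_2>0\}\).
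\end{theorem}

\begin{theorem}[Unique continuation and local expansion \cite{HW}]\label{thm:HW}
Let \(w\in H^2_{\mathrm{loc}}\) be a nonzero solution of \(\Delta w+W\cdot\nabla w+Vw=0\) in a connected open subset of \(\R^2\), with \(W\) and \(V\) locally bounded. Then \(w\) does not vanish on any open set. If \(w\) is smooth, then at each zero the first nonzero term of its Taylor expansion is a harmonic polynomial.
\end{theorem}

In particular, if \(w\in H^2(\Om)\cap H^1_0(\Om)\) solves \(\Delta w+Vw=0\) with \(V\) bounded, and \(\partial_nw=0\) almost everywhere on a boundary arc, then \(w\equiv0\). To see this, extend \(w\) by zero across the arc.

\begin{lemma}\label{lem:nodal}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let \(w\in C(\cl\Om)\) vanish on \(\partial\Om\), and let each of \(\{w>0\}\) and \(\{w<0\}\) be connected or empty. Then \(\partial_nw\) cannot have alternating signs at four cyclically ordered boundary points near which \(\partial\Om\) and \(w\) are \(C^1\).
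\item Let \(u,v\) be positive solutions of the Dirichlet problem for \(-\Delta u=f(u)\), where \(f\) is any strictly convex \(C^1\) function on \([0,\infty)\). If both are continuous on \(\cl\Om\) and have Morse index at most one, then \(w=u-v\) satisfies the hypothesis of \textup{(a)}.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A path in \(\{w>0\}\) joining two of the points would have to cross a path in \(\{w<0\}\) joining the other two.

(b) If \(D\) is a component of \(\{w>0\}\), then \(w\ind_D\in H^1_0(\Om)\), and the second variation at \(u\) satisfies
\[
 Q(w\ind_D)=\int_D\bigl(f(u)-f(v)-f'(u)w\bigr)w\dd x<0 .
\]
Two such components would give \(u\) Morse index at least two. For \(\{w<0\}\), exchange \(u\) and \(v\).
\end{proof}

When \(\Om\) is regular and \(w\in C^1(\cl\Om)\), part (a) says that either \(\partial_nw\) does not change sign, or \(\partial\Om\) is the union of two arcs with \(\partial_nw\ge0\) on one and \(\partial_nw\le0\) on the other.

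\section{The stress potential and the hodograph equation}\label{sec:hodograph}

\subsection{The Pohozaev identity and the flux body}
For a solution \(u\), set
\[
 q=|\nabla u|,\qquad P=\tfrac12q^2+F(u),\qquad
 T=\nabla u\otimes\nabla u-\bigl(\tfrac12q^2-F(u)\bigr)\Id .
\]
The equation gives \(\diver T=0\). Equivalently, the rows of the cofactor matrix of \(T\) are curl free. Hence there is a Lipschitz map \(Y\in H^2(\Om;\R^2)\), unique up to a constant, with
\begin{equation}\label{eq:Y}
 DY=P\,\Id-\nabla u\otimes\nabla u .
\end{equation}
Since \(DY\) is symmetric with trace \(2F(u)\), and \(\nabla u=-qn\) on the boundary,
\begin{equation}\label{eq:Yprop}
 \Delta Y=2f(u)\nabla u\quad\hbox{in }\Om,\qquad
 \partial_\tau Y=\tfrac12q^2\tau\quad\hbox{a.e. on }\partial\Om .
\end{equation}
For a Lipschitz vector field \(X\) on \(\R^2\), a change of variables and two integrations by parts give the Pohozaev identity
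\begin{equation}\label{eq:pohozaev}
 \begin{aligned}
 -\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}I\bigl(u\circ(\mathrm{id}+tX)^{-1}\bigr)
 &=\int_\Om T:DX\dd x\\
 &=\frac12\int_{\partial\Om}q^2X\cdot n\dd\sigma
 =\int_{\partial\Om}Y\cdot R\,\partial_\tau X\dd\sigma .
 \end{aligned}
\end{equation}

For the rest of this section \(\Om\) is regular, with support function \(h\). Let \(P_0(\vt)>0\) and \(k(\vt)\) be the values of \(P\) and \(Y\cdot n\) at the boundary point with normal \(n(\vt)\). By \eqref{eq:Yprop}, at that point
\begin{equation}\label{eq:flux}
 Y=kn+k'\tau,\qquad k+k''=P_0\,(h+h'')>0 .
\end{equation}
Thus \(k\) is the support function of a regular convex body \(K\), bounded by \(Y(\partial\Om)\). This is the \emph{flux body} of \(u\). It is defined up to translation.

\subsection{Hodograph variables}
Where \(\nabla u\ne0\), define \(\vt(x)\in S^1\) by \(\nabla u=-q\,n(\vt)\). On \(\partial\Om\) this is the angle of the outer normal. The equation gives
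\begin{equation}\label{eq:conjugate}
 R\nabla P=\partial_1u\,\nabla\partial_2u-\partial_2u\,\nabla\partial_1u=q^2\nabla\vt .
\end{equation}
Consequently,
\begin{equation}\label{eq:Peq}
 \diver(q^{-2}\nabla P)=0\quad\hbox{where }\nabla u\ne0,\qquad
 \partial_nP=-\kappa q^2<0\quad\hbox{on }\partial\Om .
\end{equation}
By the second relation and analyticity, \(P\) is not constant on any open set.

\begin{lemma}\label{lem:chart}
Let \(b=\min\{P(x):\nabla u(x)=0\}\), and assume that \(b>0\). Then \((\vt,P)\) is a \(C^1\) diffeomorphism from \(\{x\in\cl\Om:P<b\}\) onto \(\{(\vt,P):P_0(\vt)\le P<b\}\).
\end{lemma}
\begin{proof}
Suppose that \(\nabla P(y)=0\) and \(P(y)<b\). By Theorem~\ref{thm:HW} and \eqref{eq:conjugate}, the leading terms of \(P-P(y)\) and \(q(y)^2(\vt-\vt(y))\) at \(y\) are conjugate harmonic polynomials, up to sign, of some degree \(j\ge2\). So such points are isolated, and the map \((\vt,P)\) has local degree \(\pm j\) at \(y\). Call the countably many angles \(\vt(y)\) exceptional.

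Fix a nonexceptional angle \(\vt_0\) and a number \(c<b\). The compact set \(\{\vt=\vt_0,\ P\le c\}\) is a \(C^1\) curve tangent to \(\nabla P\), so \(P\) is strictly monotone on each of its components. Each component therefore begins on \(\partial\Om\) and, since \(\nabla P\) points inward there, ends on \(\{P=c\}\). Only one boundary point has angle \(\vt_0\). Hence the set is empty if \(P_0(\vt_0)>c\), and otherwise \(P\) maps it bijectively onto \([P_0(\vt_0),c]\).

Near a point \(y\) as above, values with nonexceptional angle would be taken at least \(j\) times. So there is no such point, and the lemma follows.
\end{proof}

For \(c>0\), let \(\gamma(c)>s_0\) be the positive root of \(F=c\). For \(0\le s\le\gamma(c)\), define
\[
 \rho(s,c)=\sqrt{2(c-F(s))},\qquad S(s,c)=\int_0^s\rho(r,c)\dd r,\qquad J(c)=S(\gamma(c),c).
\]
For \(s<\gamma(c)\),
\[
 S_c(s,c)=\int_0^s\frac{\dd r}{\rho(r,c)},\qquad G(s,c):=-S_{cc}(s,c)=\int_0^s\frac{\dd r}{\rho(r,c)^3}.
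\]
Since \(f(\gamma(c))>0\), the function \(S_c\) is continuous up to \(s=\gamma(c)\), and \(J\) is \(C^1\) with \(J'(c)=S_c(\gamma(c),c)>0\).

In the setting of Lemma~\ref{lem:chart}, call \((\vt,P)\in S^1\times[0,b)\) \emph{inner} if \(P>P_0(\vt)\), and \emph{outer} otherwise. At inner points, \(x\), \(u\), and \(Y\) are functions of \((\vt,P)\), with \(0<u<\gamma(P)\) and \(q=\rho(u,P)\). Define
\[
 m(\vt,P)=
 \begin{cases}
 (Y-Px)\cdot n(\vt)-S(u,P)&\hbox{at inner points},\\
 k(\vt)-Ph(\vt)&\hbox{at outer points}.
 \end{cases}
\]

\begin{lemma}\label{lem:hodograph}
The function \(m\) is \(C^2\) on \(S^1\times[0,b)\). At inner points,
\begin{equation}\label{eq:inner}
 m+m_{\vt\vt}=-S(u,P)<0,\qquad m_{PP}=G(u,P)>0,
\end{equation}
and \(x=-(m_P+S_c(u,P))n-m_{P\vt}\tau\). At outer points,
\begin{equation}\label{eq:outer}
 m+m_{\vt\vt}\ge0,\qquad m_{PP}=0 .
\end{equation}
For \(0<c<b\), the function \(H=m(\cdot,c)+J(c)\) satisfies \(H+H''>0\).
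\end{lemma}
\begin{proof}
By \eqref{eq:Y}, \(\mathrm d(Y-Px)=qn\dd u-x\dd P\). Also \(\mathrm dS=q\dd u+S_c\dd P\) and \(\mathrm du=-q\,n\cdot\mathrm dx\). The terms containing \(\mathrm du\) cancel in \(\mathrm dm\), and we find
\begin{equation}\label{eq:firstder}
 m_\vt=(Y-Px)\cdot\tau,\qquad m_P=-x\cdot n-S_c(u,P).
\end{equation}
They cancel again in the next differentiation:
\[
 \mathrm dm_\vt=-(Y-Px)\cdot n\dd\vt-x\cdot\tau\dd P,\qquad
 \mathrm dm_P=-x\cdot\tau\dd\vt+G(u,P)\dd P .
\]
This proves the assertions at inner points. At outer points, \eqref{eq:flux} gives \(m+m_{\vt\vt}=(P_0-P)(h+h'')\). On the interface, \(u=0\), \(x=hn+h'\tau\), and \(Y=kn+k'\tau\), so the two definitions agree together with their first and second derivatives. The last assertion follows from \eqref{eq:inner}, \eqref{eq:outer}, and \(S(u,c)<J(c)\).
\end{proof}

\section{Comparison of solutions with the same flux body}\label{sec:compare}

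\subsection{An inequality for the one-dimensional action}
We shall rescale \(P\) by a factor \(a\) and \(m\) by \(J(a)\). For \(\lambda=0\), this would leave \eqref{eq:inner} unchanged. The next lemma says that for \(\lambda>0\) the rescaled equation depends monotonically on \(a\).

\begin{lemma}\label{lem:action}
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function \(\eta(b)=bJ'(b)/J(b)\) is strictly increasing on \((0,\infty)\).
\item Let \(0<a<b\), \(0<t<1\), \(0<s_1<\gamma(at)\), and \(0<s_2<\gamma(bt)\). Then
\[
 \frac{S(s_1,at)}{J(a)}\le\frac{S(s_2,bt)}{J(b)}
 \quad\Longrightarrow\quad
 \frac{a^2G(s_1,at)}{J(a)}<\frac{b^2G(s_2,bt)}{J(b)} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{An integral inequality.} Fix \(b>0\), and put \(\alpha=\eta(b)-\frac12\) and \(g(r)=\alpha rf(r)-F(r)\). Differentiation in \(s\) verifies that
\begin{equation}\label{eq:Sigma}
 \Sigma(s,c):=\eta(b)S(s,c)-cS_c(s,c)=\alpha s\rho(s,c)+\int_0^s\frac{g(r)}{\rho(r,c)}\dd r .
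\end{equation}
Taking \(c=b\) and \(s=\gamma(b)\), we obtain
\begin{equation}\label{eq:balance}
 \int_0^{\gamma(b)}\frac{g(r)}{\rho(r,b)}\dd r=0 .
\end{equation}
With \(\delta=\frac1{p+1}-\alpha\), we have
\[
 g(r)=\lambda\Bigl(\frac12-\frac1{p+1}\Bigr)r^2-\delta\,rf(r)=\lambda\Bigl(\frac12-\alpha\Bigr)r^2-\delta\,r^{p+1}.
\]
Integration by parts gives \(\int_0^{\gamma(b)}rf(r)\rho(r,b)^{-1}\dd r=J(b)>0\). So the first expression for \(g\) and \eqref{eq:balance} force \(\delta>0\). By the second expression, \(g>0\) on an interval \((0,r_*)\) and \(g<0\) on \((r_*,\infty)\), and \eqref{eq:balance} gives \(r_*<\gamma(b)\). The first expression shows that \(f(r_*)>0\), that is, \(r_*^{p-1}>\lambda\). Therefore
\[
 \omega(r):=-\frac{g(r)}{f(r)}=\delta\,r\,\frac{r^{p-1}-r_*^{p-1}}{r^{p-1}-\lambda}
\]
vanishes at \(r_*\) and has positive derivative on \([r_*,\infty)\).

We claim that, for \(0<c<b\) and \(0<s\le\gamma(c)\),
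\begin{equation}\label{eq:key}
 \int_0^sg(r)\chi(r)\dd r>0,\qquad\hbox{where}\quad
 \chi(r)=\frac1{\rho(r,c)}+\frac{3\rho(s,c)^4}{\rho(r,c)^5}.
\end{equation}
This is clear if \(s\le r_*\). If \(s>r_*\), note that \(f\chi=-W'\), where
\[
 W(r)=\rho(r,c)-\frac{\rho(s,c)^4}{\rho(r,c)^3}<\rho(r,b),\qquad W(s)=0 .
\]
Note also that \(\chi(r)>1/\rho(r,b)\). Integrating by parts twice and using \eqref{eq:balance}, we find
\begin{align*}
 -\int_{r_*}^sg\chi\dd r=\int_{r_*}^s\omega'W\dd r
 &<\int_{r_*}^{\gamma(b)}\omega'(r)\rho(r,b)\dd r
 =-\int_{r_*}^{\gamma(b)}\frac{g(r)}{\rho(r,b)}\dd r\\
 &=\int_0^{r_*}\frac{g(r)}{\rho(r,b)}\dd r<\int_0^{r_*}g\chi\dd r .
\end{align*}
This proves \eqref{eq:key}.

\emph{Proof of \textup{(a)}.} For \(s=\gamma(c)\), relations \eqref{eq:Sigma} and \eqref{eq:key} give \(\eta(b)J(c)-cJ'(c)>0\). Thus \(\eta(c)<\eta(b)\).

\emph{Proof of \textup{(b)}.} Since \(\rho+\rho^4\rho_{cc}=0\) and \((1/\rho)_{cc}=3/\rho^5\), the same two relations give
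\begin{equation}\label{eq:Sigmapos}
 \Sigma+\rho^4\Sigma_{cc}=\int_0^sg\chi\dd r>0\qquad(0<c<b,\ 0<s<\gamma(c)).
\end{equation}
Let \(\sigma=S(s_2,bt)/J(b)<J(bt)/J(b)\). By (a), the ratio \(J(yt)/J(y)\) decreases in \(y\). So for each \(y\in[a,b]\) there is a unique \(s(y)\in(0,\gamma(yt))\) with \(S(s(y),yt)=\sigma J(y)\), and \(s(y)\) is \(C^1\). Write \(c=yt\), and form \(\Sigma\) with \(y\) in place of \(b\). Then \(ys'(y)=\Sigma/\rho\) and \(\Sigma_{cc}=(2-\eta(y))G+cG_c\). Hence
\[
 \frac{\mathrm d}{\mathrm dy}\,\frac{y^2G(s(y),yt)}{J(y)}
 =\frac y{J(y)}\left(\Sigma_{cc}+\frac\Sigma{\rho^4}\right)>0
\]
by \eqref{eq:Sigmapos}. Since \(s(b)=s_2\), \(s(a)\ge s_1\), and \(G\) increases in \(s\), the conclusion follows.
\end{proof}

\begin{remark}\label{rem:limits}
Inequality \eqref{eq:key} requires \(g\ge0\) near zero. For \(\lambda<0\), and for \(f(s)=se^{s^2}\), one has \(\alpha<\frac12\) and \(g(r)\sim(\alpha-\frac12)f'(0)r^2<0\). This is why the method does not cover these cases.
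\end{remark}

\subsection{The sliding argument}
Suppose that \(\Om\) is regular and \(u\) has a single critical point \(x_0\). By \eqref{eq:Peq} and the strong maximum principle, \(P\) attains its maximum over \(\cl\Om\) only at \(x_0\). Thus \(b=P(x_0)>\max P_0>0\) and \(u(x_0)=\gamma(b)\). As \(P\uparrow b\), the point \(x(\vt,P)\) tends to \(x_0\) uniformly in \(\vt\). So \(m\) and \(m_P\) extend continuously to \(P=b\), and by \eqref{eq:firstder}
\begin{equation}\label{eq:top}
 m(\vt,b)=(Y(x_0)-bx_0)\cdot n-J(b),\qquad m_P(\vt,b)=-x_0\cdot n-J'(b).
\end{equation}

\begin{proposition}\label{prop:compare}
Let \(u_1,u_2\) be solutions on regular convex domains \(\Om_1,\Om_2\), each with exactly one critical point. If their flux bodies are translates of each other, then \(u_2\) is a translate of \(u_1\).
\end{proposition}
\begin{proof}
Choose the constants in the potentials so that both flux bodies have the same support function \(k\), with Steiner point at the origin. Then \(k>0\). Let \(b_i\) and \(m_i\) correspond to \(u_i\), with \(b_1\le b_2\). For \(0<a\le b_i\) and \((\vt,t)\in S^1\times[0,1]\), set
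\[
 M_i^a(\vt,t)=\frac{m_i(\vt,at)-t\,\xi_i(a)\cdot n(\vt)}{J(a)},\qquad
 \xi_i(a)=\frac1\pi\int_0^{2\pi}m_i(\vt,a)\,n(\vt)\dd\vt ,
\]
and write \(M=M_2^{b_2}\). These functions are jointly continuous in \((a,\vt,t)\). By \eqref{eq:top}, \(M_i^{b_i}(\vt,1)=-1\). We claim that
\begin{equation}\label{eq:slide}
 M_1^a>M\quad\hbox{on }S^1\times[0,1]\qquad(0<a<b_1).
\end{equation}

\emph{The ends of the cylinder.} At \(t=0\), the inequality reads \(k/J(a)>k/J(b_2)\), which is true. By Lemma~\ref{lem:hodograph}, \(m_1(\cdot,a)+J(a)\) is the support function of a convex body, and its Steiner point \(\xi_1(a)\) is interior. Hence \(M_1^a(\vt,1)>-1=M(\vt,1)\).

\emph{Small values of \(a\).} The function \(M\) is convex in \(t\), so \(M\le k/J(b_2)\). As \(a\downarrow0\), the numerator of \(M_1^a\) tends uniformly to \(k\), while \(J(a)\le J(b_2/2)<J(b_2)\). So \eqref{eq:slide} holds for small \(a\).

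\emph{Interior contact.} If \eqref{eq:slide} fails, there are \(a<b_1\) and a point \((\vt,t)\), with \(0<t<1\), at which \(M_1^a-M\) attains the minimum value zero. The terms containing \(\xi_i\) are annihilated by \(1+\partial_\vt^2\) and by \(\partial_t^2\). Therefore
\begin{align}
 \frac{(m_1+\partial_\vt^2m_1)(\vt,at)}{J(a)}&\ge\frac{(m_2+\partial_\vt^2m_2)(\vt,b_2t)}{J(b_2)},\label{eq:touch1}\\
 \frac{a^2\,\partial_P^2m_1(\vt,at)}{J(a)}&\ge\frac{b_2^2\,\partial_P^2m_2(\vt,b_2t)}{J(b_2)}.\label{eq:touch2}
\end{align}
Suppose that \((\vt,b_2t)\) is inner for \(u_2\). By \eqref{eq:touch2}, the point \((\vt,at)\) is then inner for \(u_1\). In view of \eqref{eq:inner}, the two inequalities contradict Lemma~\ref{lem:action}(b). Suppose instead that \((\vt,b_2t)\) is outer for \(u_2\). By \eqref{eq:touch1}, the point \((\vt,at)\) is outer for \(u_1\). Then \((M_1^a-M)(\vt,\cdot)\) is affine on \([0,t]\), and it vanishes at \(t\) together with its derivative. It therefore vanishes at \(0\), which we have excluded. This proves \eqref{eq:slide}.

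\emph{Conclusion.} Letting \(a\uparrow b_1\) gives \(M_1^{b_1}\ge M\), with equality at \(t=1\). Hence \(\partial_tM_1^{b_1}\le\partial_tM\) at \(t=1\). Averaging over \(\vt\) and using \eqref{eq:top}, we obtain \(\eta(b_1)\ge\eta(b_2)\). By Lemma~\ref{lem:action}(a), \(b_1=b_2\). We may now exchange the two solutions, and we find \(M_1^{b_1}=M_2^{b_2}\). Thus \(m_1-m_2=P\,\xi\cdot n\) for a fixed vector \(\xi\). After translating \(u_2\) and its potential, we have \(m_1=m_2\). By Lemma~\ref{lem:hodograph}, \(m\) determines the inner set and the functions \(u(\vt,P)\) and \(x(\vt,P)\) on it. Hence \(u_1=u_2\).
\end{proof}

\section{Optimal domains and their ground states}\label{sec:shape}
Let \(K\) be a nonempty compact convex set. We say that \(\Om\) is \emph{optimal for \(K\)} if it minimizes \(E+L_K\) among bounded convex domains. We say that \(\Om\) is \emph{optimal} if this holds for some \(K\).

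\subsection{Existence, first variation, and regularity}

\begin{lemma}\label{lem:first}
Let \(\Om\) be optimal for \(K\), and let \(Y\) be the potential of any ground state \(u\) on \(\Om\). For every \(Z\in L^\infty(\partial\Om;\R^2)\) with \(\int_{\partial\Om}Z\dd\sigma=0\),
\begin{equation}\label{eq:first}
 \int_{\partial\Om}\bigl(k(n+Z)-k(n)-Y\cdot Z\bigr)\dd\sigma\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Since \(Z\) has mean zero, there is a Lipschitz field \(X\) on \(\R^2\) with \(R\,\partial_\tau X=Z\) on \(\partial\Om\). For small \(t\), the map \(\Phi_t=\mathrm{id}+tX\) is bi-Lipschitz. Compare \(\Om\) with the convex hull of \(\Phi_t(\Om)\). By \eqref{eq:hull},
\[
 \Lambda(u\circ\Phi_t^{-1})+\int_{\partial\Om}k(n+tZ)\dd\sigma\ge I(u)+\int_{\partial\Om}k(n)\dd\sigma .
\]
By \eqref{eq:LambdaI} and \eqref{eq:pohozaev}, the first term is \(I(u)-t\int Y\cdot Z\dd\sigma+O(t^2)\). Thus the convex function \(t\mapsto\int(k(n+tZ)-k(n)-tY\cdot Z)\dd\sigma\) vanishes at \(0\) and has nonnegative right derivative there. Its value at \(t=1\) is therefore nonnegative.
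\end{proof}

\begin{lemma}\label{lem:exist}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(K\) is a regular convex body, then some domain is optimal for \(K\). Every such domain is regular, and each of its ground states has flux body \(K\).
\item A bounded convex domain that is a Hausdorff limit of optimal domains is optimal.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Along a minimizing sequence, the bound on \(L_K\) controls the diameter, and the bound on \(E\) keeps the area away from zero. After translations, Blaschke's selection theorem gives a minimizer \(\Om\).

Since \(k\) is \(C^1\) away from the origin, \eqref{eq:first} with small multiples of \(Z\) shows that \(\nabla k(n)-Y\) is almost everywhere constant on \(\partial\Om\). The map \(\nabla k:S^1\to\partial K\) is bi-Lipschitz and \(Y\) is Lipschitz. So \(n\) is Lipschitz, and \(\partial\Om\) is \(C^{1,1}\). It follows that \(u\in C^{1,1/2}(\cl\Om)\), and that \(q>0\) on \(\partial\Om\) by Hopf's lemma. Differentiating along the boundary and using \eqref{eq:Yprop}, we obtain \((k+k'')\kappa=q^2/2\). Thus \(\kappa\) is positive and of class \(C^{1/2}\), and \(Y(\partial\Om)\) is a translate of \(\partial K\).

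(b) Let \(\Om_j\to\Om\), with \(\Om_j\) optimal for \(K_j\). Comparison with \(\frac12\Om_j\) gives \(L_{K_j}(\Om_j)\le2E(\frac12\Om_j)\le C\). The domains \(\Om_j\) eventually contain a fixed disk, so the perimeters of the \(K_j\) are bounded. After translations, a subsequence of \(K_j\) converges to some \(K\). By continuity, \(\Om\) is optimal for \(K\).
\end{proof}

\subsection{Comparison with translates}

\begin{lemma}\label{lem:second}
Let \(u\) be a ground state on a regular optimal domain \(\Om\). Let \(e\) be a unit vector, and put \(z=\max\{\partial_eu,0\}\). There are constants \(\ell\in\R\) and \(C>0\) such that
\begin{equation}\label{eq:second}
 \mathcal Q(\psi,a):=Q(\psi)+2aQ(\psi,z)+C\Bigl(a\ell-\int_\Om u^p\psi\dd x\Bigr)^2\ge0
\end{equation}
for all \(\psi\in H^1_0(\Om)\) and \(a\in\R\).
\end{lemma}
\begin{proof}
By homogeneity and density, it suffices to take \(a=1\) and \(\psi\in C_c^\infty(\Om)\). For small \(t>0\), put
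\[
 v=u(\cdot+te),\qquad u^+=\max\{u,v\},\qquad u^-=\min\{u,v\}.
\]
Then \(u^\pm\pm t\psi\in H^1_0(\Om^\pm)\), where \(\Om^+=\Om+[-te,0]\) and \(\Om^-=\Om\cap(\Om-te)\) are convex. Since \(\Om^-+[0,te]\subset\Om\), linearity and monotonicity give \(L_K(\Om^+)+L_K(\Om^-)\le2L_K(\Om)\). Optimality therefore implies
\begin{equation}\label{eq:twocomp}
 \Lambda(u^++t\psi)+\Lambda(u^--t\psi)\ge2I(u).
\end{equation}

We have \(I(u^+)+I(u^-)=2I(u)\) and \(N(u^+)+N(u^-)=0\). Moreover,
\[
 N(u^+)=N(u^+)-N(u)=\int_{\R^2}\nabla(u+v)\cdot\nabla(v-u)_+\dd x+O(t)=O(t),
\]
because \(|v-u|\le Ct\) and the Laplacian of the zero extension of \(u\) is a finite measure. Choose a sequence \(t\downarrow0\), independent of \(\psi\), along which \(N(u^+)/t\) converges, and call the limit \((p-1)\ell\).

Near the support of \(\psi\), we have \((u^+-u)/t\to z\) and \((u^--u)/t\to\partial_eu-z\), uniformly and in \(H^1\). Using the equation and \(Q(\psi,\partial_eu)=0\), we obtain for both signs
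\begin{align*}
 I(u^\pm\pm t\psi)&=I(u^\pm)+t^2\bigl(Q(\psi,z)+\tfrac12Q(\psi)\bigr)+o(t^2),\\
 N(u^\pm\pm t\psi)&=\pm(p-1)\,t\Bigl(\ell-\int_\Om u^p\psi\dd x\Bigr)+o(t).
\end{align*}
Inserting these expansions and \eqref{eq:LambdaI} into \eqref{eq:twocomp} proves \eqref{eq:second}.
\end{proof}

\begin{proposition}\label{prop:onepeak}
Let \(u\) be a ground state on a regular optimal domain. Then \(u\) has exactly one critical point, and \(D^2u\) is invertible there. Moreover, \(u\) is nondegenerate.
\end{proposition}
\begin{proof}
A vector on which the nonnegative quadratic form \(\mathcal Q\) vanishes lies in the kernel of \(\mathcal Q\). We use this twice.

\emph{Nodal domains of \(\partial_eu\).} On the boundary, \(\partial_eu=-q\,e\cdot n\) is positive on one open arc and negative on the complementary open arc. Suppose that a component \(D\) of \(\{\partial_eu\ne0\}\cap\Om\) touches neither arc. Then \(\psi_D=\ind_D\,\partial_eu\) lies in \(H^1_0(\Om)\), and \(Q(\psi_D)=Q(\psi_D,\partial_eu)=0\). On \(D\), the function \(z\) equals either \(\psi_D\) or \(0\), so \(Q(\psi_D,z)=0\) as well.

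Choose \((a,a')\ne(0,0)\) with \(a\ell=a'\int u^p\psi_D\). Then \(\mathcal Q(a'\psi_D,a)=0\), and hence \(Q(a'\psi_D+az,\psi)=0\) for every \(\psi\in H^1_0(\Om)\). Thus \(a'\psi_D+az\) solves the linearized equation in \(\Om\). It vanishes near the negative arc, so it vanishes identically. Near the positive arc it equals \(a\,\partial_eu\), so \(a=0\), and then \(a'=0\). This contradiction shows that \(\{\partial_eu>0\}\) and \(\{\partial_eu<0\}\) are connected.

\emph{Critical points.} If \(\partial_eu\) and its gradient vanished at an interior point, Theorem~\ref{thm:HW} would give at least four sectors of alternating sign there. A path in \(\{\partial_eu>0\}\) joining two positive sectors would then separate two negative ones. Hence, for every \(e\), we have \(\nabla\partial_eu\ne0\) wherever \(\partial_eu=0\) in \(\Om\).

It follows that \(D^2u\) is invertible at each critical point of \(u\). Taking \(e\) orthogonal to \(\nabla u\) in \eqref{eq:conjugate}, we also see that \(\nabla P\ne0\) wherever \(\nabla u\ne0\). At a critical point of \(u\),
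\[
 D^2P=(D^2u)^2-\Delta u\,D^2u=-(\det D^2u)\,\Id ,
\]
so \(\nabla P\) has index \(+1\) there. Since \(\partial_nP<0\) on \(\partial\Om\), the indices sum to one. So there is exactly one critical point.

\emph{Nondegeneracy.} Let \(\psi\ne0\) lie in the kernel of the linearized operator. Then \(\int u^p\psi=0\), so \(\mathcal Q(\psi,0)=0\). Pairing with \((0,1)\) gives, for every \(e\),
\[
 0=Q(\psi,z)=\int_{\partial\Om\cap\{e\cdot n<0\}}q\,|e\cdot n|\,\partial_n\psi\dd\sigma .
\]
Since \(u\) has Morse index one, \(\psi\) is a second eigenfunction, and it has two nodal domains by Courant's theorem. By Lemma~\ref{lem:nodal}(a), there is an \(e\) such that \(\partial_n\psi\) does not change sign on \(\{e\cdot n<0\}\). Then \(\partial_n\psi\) vanishes on this arc, which contradicts unique continuation.
\end{proof}

\begin{proposition}\label{prop:identify}
Let \(u\) be a solution with exactly one critical point on a regular convex domain \(\Om\). Then \(\Om\) is optimal, and \(u\) is its only ground state.
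\end{proposition}
\begin{proof}
Let \(K\) be the flux body of \(u\). Let \(\Om'\) be optimal for \(K\), and let \(u'\) be any ground state on \(\Om'\). By Lemma~\ref{lem:exist}(a) and Proposition~\ref{prop:onepeak}, \(\Om'\) is regular, and \(u'\) has flux body \(K\) and one critical point. By Proposition~\ref{prop:compare}, \(u'\) is a translate of \(u\). In particular, we may take \(\Om'=\Om\). A bounded domain is not invariant under a nonzero translation, so every ground state on \(\Om\) equals \(u\).
\end{proof}

\section{Critical points in domains with an axis of symmetry}\label{sec:axis}

\begin{proposition}\label{prop:axis}
If a regular convex domain is symmetric about \(\{x_2=0\}\), then every solution has exactly one critical point.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:GNN}, the critical points lie on the axis, and \(0<\vt<\pi\) where \(x_2>0\). By analyticity there are finitely many of them. Hopf's lemma for \(\partial_2u\) gives \(\partial_{22}u<0\) on the axis. By \eqref{eq:Y}, the component \(Y_2\) is constant on the axis, and we normalize it to vanish there. Along the upper half of \(\partial\Om\), \eqref{eq:flux} gives \(\mathrm dY_2=(k+k'')\cos\vt\dd\vt\). So \(Y_2\) first increases and then decreases, and \(Y_2\ge0\) there.

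\emph{Step 1: \(F(u)>0\) at every critical point.} Suppose that \(F(u(x_*))\le0\) at a critical point \(x_*\). On the vertical segment above \(x_*\), we have \(F(u)\le0\), \(\partial_1u=O(x_2^2)\), and \(|\partial_2u|\ge x_2/C\) for small \(x_2>0\). Hence
\[
 \partial_2Y_2=F(u)+\tfrac12(\partial_1u)^2-\tfrac12(\partial_2u)^2<0
\]
there, and \(Y_2<0\) at \(x_*+\eps e_2\) for small \(\eps>0\), where \(e_2=(0,1)\). Follow the flow of \(-\nabla u\) from this point. The coordinate \(x_2\) increases, so the trajectory reaches the upper half of \(\partial\Om\). Along it \(F(u)\le0\), and \eqref{eq:Y} gives \(\mathrm dY_2=(F(u)-\frac12q^2)\dd x_2<0\). This contradicts \(Y_2\ge0\) on the boundary.

Consequently, the number \(b\) of Lemma~\ref{lem:chart} is positive. It equals \(F(u(x_*))\), where \(x_*\) is now a critical point with the smallest value of \(u\). For \(0<c\le b\), define the \(C^1\) function
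\[
 \mu_c=Y_2-cx_2+\sigma_c,\qquad \sigma_c=J(c)-S\bigl(\min\{u,\gamma(c)\},c\bigr)\ge0 .
\]
Where \(u\le\gamma(c)\), put \(w=\nabla u+\rho(u,c)e_2\). From \eqref{eq:Y} we compute
\begin{equation}\label{eq:square}
 P-c=\tfrac12|w|^2-\rho(u,c)\,w_2,\qquad \nabla\mu_c=\tfrac12|w|^2e_2-w_2\,w .
\end{equation}
In particular, \(|\nabla\mu_c|=\frac12|w|^2\). We record a consequence. Suppose that along a ray \(y+r\,n(\phi)\), with \(0<\phi<\pi\), we have \(u\le\gamma(c)\) and
\begin{equation}\label{eq:ray}
 w=d\,r^j\,n(\phi)+o(r^j)\quad\hbox{as }r\downarrow0,\qquad d\ne0 .
\end{equation}
Then \(\partial_r\mu_c=-\frac12d^2r^{2j}\sin\phi+o(r^{2j})\), so \(\mu_c\) initially decreases strictly along the ray.

\emph{Step 2: for \(0<c<b\), we have \(\mu_c\ge0\) on \(D=\{x\in\cl\Om:x_2\ge0,\ P\ge c\}\).} On the axis, \(\mu_c=\sigma_c\ge0\). Next let \(H=m(\cdot,c)+J(c)\) and \(\Gamma=Hn+H'\tau\). If \(x\in D\) lies on \(\{P=c\}\) or on \(\partial\Om\), then \eqref{eq:firstder} or \eqref{eq:flux}, respectively, gives
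\[
 \Gamma(\vt(x))=Y(x)-cx+\sigma_c(x)\,n(\vt(x)).
\]
By Lemma~\ref{lem:chart}, each angle in \([0,\pi]\) arises from such a point, and the angles \(0\) and \(\pi\) arise from points of the axis. So \(\Gamma_2(0)=\Gamma_2(\pi)=0\). Since \(\Gamma_2'=(H+H'')\cos\vt\) and \(H+H''>0\), we have \(\Gamma_2\ge0\) on \([0,\pi]\). At all these points, therefore,
\[
 \mu_c=\Gamma_2+\sigma_c\,(1-\sin\vt)\ge0 .
\]

It remains to exclude a local minimum of \(\mu_c\) at a point \(y\in\Om\) with \(y_2>0\). If \(u(y)>\gamma(c)\), then \(\Delta\mu_c=2f(u)\partial_2u<0\) at \(y\) by \eqref{eq:Yprop}, which is impossible. Otherwise \(w(y)=0\) by \eqref{eq:square}, and \(u(y)<\gamma(c)\) because \(\nabla u(y)\ne0\). Near \(y\), the function \(\zeta=S_c(u,c)+x_2\) satisfies
\[
 \nabla\zeta=\frac w{\rho(u,c)},\qquad
 \Delta\zeta=\frac{f(u)}{\rho(u,c)}\,(\nabla\zeta-2e_2)\cdot\nabla\zeta .
\]
It is not constant, since \(\partial_1u\) does not vanish on an open set. By Theorem~\ref{thm:HW}, the leading term of \(\zeta-\zeta(y)\) is a harmonic polynomial of degree at least two. The gradient of this polynomial is radial and nonzero on at least four equally spaced rays, one of which points into the open upper half-plane. So \eqref{eq:ray} holds on that ray, and \(y\) is not a local minimum.

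\emph{Step 3: a second critical point is impossible.} Suppose that there is one. Then \(u\) increases along the axis from \(x_*\) to a neighboring critical point, so \(\partial_{11}u(x_*)\ge0\). Place \(x_*\) at the origin, use polar coordinates \((r,\phi)\), and write \(f_*=f(u(x_*))>0\). Let \(U(x_2)\) solve \(U''=-f(U)\), with \(U(0)=u(x_*)\) and \(U'(0)=0\). For small \(x_2>0\),
\[
 -U'=\rho(U,b)=f_*x_2+O(x_2^3).
\]
The function \(u-U\) solves a linear equation, is even in \(x_2\), and does not vanish identically. By Theorem~\ref{thm:HW}, its leading term is \(H_0=a\,r^j\cos j\phi\), with \(j\ge2\) and \(a\ne0\). We show that \eqref{eq:ray} holds on some ray from \(x_*\), with \(c=b\) and \(d<0\).

If \(j=2\), then \(a>0\). Put \(\nu=-\partial_{22}u(x_*)=f_*+2a\). On the vertical ray,
\[
 w=-\bigl(\nu-\sqrt{f_*\nu}\,\bigr)\,r\,e_2+O(r^2),
\]
as required. If \(j\ge3\), then on each ray with \(0<\phi<\pi\) we have \(u<\gamma(b)\) for small \(r\), and \(\rho(u,b)=\rho(U,b)-H_0/x_2+O(r^j)\). Therefore
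\[
 w=\nabla H_0-\frac{H_0}{x_2}\,e_2+O(r^j)=x_2\nabla\Bigl(\frac{H_0}{x_2}\Bigr)+O(r^j).
\]
The function \(a\cos j\phi/\sin\phi\) has \(j\ge3\) simple zeros in \((0,\pi)\), so it has a negative local minimum between two of them. On the corresponding ray, \(\nabla(H_0/x_2)\) is a negative multiple of \(n(\phi)\), as required.

Since \(\mu_b(x_*)=0\), a point \(y\) of this ray close to \(x_*\) has \(\mu_b(y)<0\). It also has \(w_2(y)<0\), so \(P(y)>b\) by \eqref{eq:square}. For \(c<b\) close to \(b\), we obtain \(\mu_c(y)<0\) and \(P(y)>c\). This contradicts Step~2.
\end{proof}

\section{Proofs of the uniqueness theorems}\label{sec:proofs}

\begin{proposition}\label{prop:alloptimal}
Every bounded convex domain is optimal.
\end{proposition}
\begin{proof}
First let \(\Om\) be regular. Put \(\Om_t=(1-t)\mathbb D+t\Om\), where \(\mathbb D\) is the unit disk. These domains are regular, with uniform \(C^{2,1/2}\) bounds. Let \(\mathcal O\) be the set of \(t\in[0,1]\) for which \(\Om_t\) is optimal. It contains \(0\) by Propositions~\ref{prop:axis} and~\ref{prop:identify}, and it is closed by Lemma~\ref{lem:exist}(b).

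To see that it is open, let \(t_j\to t\in\mathcal O\), and let \(u_j\) be a ground state on \(\Om_{t_j}\). The \(u_j\) are bounded in \(H^1\), hence in \(C^{2,1/2}\). After extension across the boundary, a subsequence converges in \(C^2\). By continuity of \(E\), the limit is a ground state \(u\) on \(\Om_t\). By Proposition~\ref{prop:onepeak} and Hopf's lemma, \(\nabla u\) has a single zero in \(\cl{\Om_t}\), and this zero is nondegenerate. So \(u_j\) has exactly one critical point for large \(j\) in the subsequence, and then \(t_j\in\mathcal O\) by Proposition~\ref{prop:identify}. Thus \(\mathcal O=[0,1]\).

Every bounded convex domain is a Hausdorff limit of regular ones, so Lemma~\ref{lem:exist}(b) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Propositions~\ref{prop:alloptimal} and~\ref{prop:onepeak}, every ground state is nondegenerate and has one critical point. By Proposition~\ref{prop:identify}, a solution with one critical point is the only ground state. This proves (a) and (b). Part (c) follows from (a) and Proposition~\ref{prop:axis}.
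\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:alloptimal}, \(\Om\) is optimal for some \(K\). Let \(u,v\) be ground states, with potentials \(Y^u,Y^v\). In \eqref{eq:first}, take \(Z=\pm a\,n\), where \(a\) is a function on \(\partial\Om\) with \(|a|\le1\) and \(\int a\,n\dd\sigma=0\). This gives \(\int a\,(k(n)-Y^u\cdot n)\dd\sigma=0\). After adding a constant to \(Y^u\), we therefore have \(Y^u\cdot n=k(n)\) almost everywhere. The same holds for \(Y^v\). By \eqref{eq:Yprop}, the Lipschitz map \(W=Y^u-Y^v\) satisfies, almost everywhere on \(\partial\Om\),
\[
 W\cdot n=0,\qquad \partial_\tau W=\delta\,\tau,\qquad\hbox{where }\delta=\tfrac12\bigl(|\nabla u|^2-|\nabla v|^2\bigr).
\]
Note that \(\delta\) and \(\partial_n(u-v)\) have opposite signs.

On a component of \(\{W\ne0\}\cap\partial\Om\), the vectors \(W\), \(\tau\), and \(\partial_\tau W\) are parallel. So the direction of \(W\) is constant, and the component is an open straight segment. On this segment \(u\) and \(v\) are \(C^1\) up to the boundary. Since \(W\) vanishes at both ends, \(\delta\) takes both signs there. Three such segments would give four points with alternating signs of \(\partial_n(u-v)\), contrary to Lemma~\ref{lem:nodal}. Hence there are at most two. Their closures cannot cover \(\partial\Om\), so \(W\) vanishes on some arc. On that arc \(\partial_n(u-v)=0\) almost everywhere, and unique continuation gives \(u=v\).

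Finally, let \(\Om_t=(1-t)\Om_0+t\Om_1\) be optimal for \(K\). Then \(E(\Om_t)+L_K(\Om_t)\le E(\Om_i)+L_K(\Om_i)\) for \(i=0,1\). Multiply these inequalities by \(1-t\) and \(t\), and add. The terms containing \(L_K\) cancel by Minkowski linearity, and \eqref{eq:BM} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TM}]
For \(\beta<4\pi\), nonnegative maximizers exist by compactness. Each is a positive solution in \(C^2(\cl\Om)\) of
\[
 -\Delta u=\theta ue^{u^2},\qquad \frac1\theta=\frac1\beta\int_\Om u^2e^{u^2}\dd x,
\]
and has Morse index at most one. The function \(\mathcal S\) is the supremum of the convex functions \(\beta\mapsto\int(e^{\beta w^2}-1)\dd x\) over \(\|\nabla w\|_2=1\). It is therefore convex, and differentiable outside a countable set. At a point of differentiability, every maximizer satisfies \(\mathcal S'(\beta)=1/\theta\).

Let \(u,v\) be two nonnegative maximizers for such a \(\beta\). They solve the same equation, and \(\int e^{u^2}=\int e^{v^2}\). The middle equality in \eqref{eq:pohozaev} holds for this nonlinearity too. Applying it with \(X=x\) and with constant \(X\), we see that \(\delta=|\nabla u|^2-|\nabla v|^2\) is orthogonal on \(\partial\Om\) to \(x\cdot n\), \(n_1\), and \(n_2\).

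Suppose that \(\delta\) changes sign. By Lemma~\ref{lem:nodal}, \(\partial\Om\) is the union of two arcs, with \(\delta\ge0\) on one and \(\delta\le0\) on the other. If the tangent lines at their endpoints meet at \(y\), put \(\varphi=(x-y)\cdot n\). If these lines are parallel to \(e\), put \(\varphi=e\cdot n\). In both cases \(\varphi\) vanishes only at the two endpoints and changes sign there. If \(\delta\) does not change sign, put \(\varphi=(x-y)\cdot n\) with \(y\in\Om\). In every case \(\delta\varphi\) has one sign and integral zero, so \(\delta\equiv0\). Unique continuation gives \(u=v\).
\end{proof}

\end{document}
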